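\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[From free products to continua of subfactors]{From free products of standard invariants to continua of hyperfinite subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free product of the standard invariants of any two proper irreducible hyperfinite subfactors of finite index, not both of index $2$, is the standard invariant of a continuum of non-isomorphic hyperfinite subfactors. This proves, for all such free products, Popa's conjecture that a non-amenable standard invariant never determines a hyperfinite subfactor.
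\end{abstract}

\maketitle

\section{Introduction}

This paper settles one case of a conjecture of Popa, and not the whole conjecture. The case is that of irreducible standard invariants which are free products. No restriction is placed on the two pieces of the product.

By the classification theorem of \cite{Ppa}, a hyperfinite subfactor with amenable standard invariant is determined by that invariant. Problem 5.4.7 of the same paper asks for the converse: does every non-amenable standard invariant that occurs in the hyperfinite $II_1$-factor occur there in at least two non-isomorphic ways? In \cite[Conjecture 6.3.3]{Ppa4}, Popa conjectures that it does, and suggests that there may be uncountably many ways.

Continuous families of irreducible hyperfinite subfactors with the same standard invariant were first found in \cite{BscNcrPpa}, and more were found in \cite{BrtVs}. These are subfactors $R^H\subseteq R\rtimes K$ of the type introduced in \cite{BscHgr}, and the arguments use the groups. The closest earlier work is the recent paper \cite{BscNcr} of Bisch and Nicoara. They obtain a continuum for the Temperley-Lieb-Jones invariant of each index in $\{5,6,\cdots,19\}\cup[20,\infty)$, and for each Fuss-Catalan invariant whose successive indices are integers at least $5$. Their subfactors are limits of explicit exact or approximate commuting squares, and are distinguished by angles between algebras of central sequences. All of these results begin with a concrete model of the standard invariant.

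No model is needed here. Let $\cG_1$ and $\cG_2$ be the standard invariants of irreducible hyperfinite subfactors of finite indices $\lambda_1,\lambda_2>1$. If $\lambda_1=\lambda_2=2$, the free product $\cG_1*\cG_2$ has index $4$ and is amenable. Our main result, Theorem \ref{main}, says that in every other case $\cG_1*\cG_2$ is the standard invariant of a continuum of pairwise stably non-isomorphic hyperfinite subfactors. This covers all free products of irreducible finite depth subfactors, starting with $A_3*A_4$ at index $3+\sqrt5$. It equally covers free products of the subfactors of \cite{WanWu}, without any knowledge of their standard invariants.

We leave the two given subfactors as they are and vary only the isomorphism along which they are glued. A generic gluing is free, by a result of Vaes \cite[Section 5]{Vs}, but this does not tell two free gluings apart. We construct a special gluing, one matrix algebra at a time, so that each new matrix algebra is in general position with respect to at least one of the two subfactors. In Section 2 we fix notation and attach a spectral radius to any composition of irreducible subfactors. The gluing is constructed in Section 3. In Section 4 we deform it by a real parameter and show that it stays free. Section 5 computes the spectral radius, which recovers the parameter, and proves the main theorem. Section 6 compares the outcome with that of \cite{BscNcr}.

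Several ideas are borrowed. The use of spectral data on central sequences as an invariant is from \cite{BscNcr}. Lemma \ref{general} is a simple case of the free independence phenomenon of \cite{Ppa2}. The deformation is Popa's malleable deformation of an infinite tensor product \cite{Ppa3}. The triangular form used in Section 5 is modelled on the cancellation argument behind Haagerup's inequality \cite{Hgr}.

\section{Free compositions and central sequences}

This section sets up our notation and the invariant that will separate the subfactors. We assume familiarity with the basic construction \cite{Jns,PmsPpa}, with bimodules and with planar algebras \cite{Jns2}. Factors are of type $II_1$ with separable predual and trace $\tau$, subfactors have finite index, and matrix subalgebras are unital. The symbol $E_A$ denotes both the trace preserving conditional expectation onto $A$ and the corresponding projection on $L^2$. Two subfactors are \emph{stably isomorphic} if they have isomorphic reductions by non-zero projections of the smaller factors.

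Let $\cH$ be a $P$-$P$ bimodule. A vector $\xi\in\cH$ is \emph{central} if $x\xi=\xi x$ for all $x\in P$. It is \emph{bounded} if $\|x\xi\|$ and $\|\xi x\|$ are at most a constant times $\|x\|_2$. Two bounded vectors define a bounded operator $\Phi_{\xi,\eta}$ on $L^2(P)$ by
\[
\ip{\Phi_{\xi,\eta}x}{y}=\ip{x\xi}{\eta y}\qquad(x,y\in P).
\]
The definition of the tensor product over $P$ gives
\begin{equation}\label{compose}
\Phi_{\xi\otimes\xi',\eta\otimes\eta'}=\Phi_{\xi',\eta'}\Phi_{\xi,\eta}.
\end{equation}
We write tensor products of bimodules by juxtaposition.

Let $N\subseteq P$ be irreducible of index $\lambda>1$, so that $\lambda\geq2$, and let $P_1=\langle P,e\rangle$ be the basic construction. From each tensor power of the $P$-$P$ bimodule $L^2(P_1)$, remove the sub-bimodule generated by its central vectors. Denote the direct sum of what remains by $\cH(N\subseteq P)$. This bimodule has no non-zero central vector, and its bounded vectors are dense. Since $P'\cap P_1=\C$, it contains $L^2(P_1)\ominus L^2(P)$, and in particular the bounded vector $\xi=e-\lambda^{-1}$. We have $\ip{E_Nx}{y}=\lambda\ip{xe}{ey}=\lambda^{-1}\ip{x}{y}+\lambda\ip{x\xi}{\xi y}$. Hence the self-adjoint contraction $q=(\lambda E_N-1)/(\lambda-1)$ satisfies
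\begin{equation}\label{q}
q=\frac{\lambda^2}{\lambda-1}\,\Phi_{\xi,\xi},\qquad q^2=\frac{(\lambda-2)q+1}{\lambda-1}.
\end{equation}

By a \emph{composition} we mean a chain $N\subseteq P\subseteq M$ in which $N\subseteq P$ and $P\subseteq M$ are irreducible, of indices $\lambda_1,\lambda_2>1$. Put $N_1=N$. Choose $N_2\subseteq P$ so that $M=\langle P,e_2\rangle$ is the basic construction of $N_2\subseteq P$. Such an $N_2$ exists and is unique up to conjugation by a unitary of $P$ \cite{Jns,PmsPpa}. Let $\cH_i$ and $q_i$ be the bimodule and the operator attached above to $N_i\subseteq P$. The composition is \emph{free} if no product
\[
\cH_{i_1}\cH_{i_2}\cdots\cH_{i_k}\qquad(k\geq1,\ i_1\neq i_2,\ i_2\neq i_3,\ \cdots)
\]
has a non-zero central vector.

The second part of the next lemma is well known; see \cite{BscJns,TrrWhl} for the free product of planar algebras. We include the argument since it is all that we use about free products.

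\begin{lemma}\label{free}
Let $N\subseteq P\subseteq M$ be a free composition.
\begin{enumerate}
\item The subfactor $N\subseteq M$ is irreducible, and $P$ is its only intermediate subfactor of index $\lambda_1$ over $N$.
\item The standard invariant of $N\subseteq M$ depends only on the standard invariants $\cG_1$ of $N\subseteq P$ and $\cG_2$ of $P\subseteq M$. It is the free product $\cG_1*\cG_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X={}_NL^2(P)_P$, so that $\overline XX=L^2(P)\oplus Z$ with $Z$ a summand of $\cH_1$. As an $N$-$N$ bimodule, $L^2(M)\ominus L^2(P)$ is a direct sum of bimodules $XY\overline X$ with $Y$ an irreducible summand of $\cH_2$. By Frobenius reciprocity, the endomorphisms of $XY\overline X$ correspond to the central vectors of
\[
\overline Y(\overline XX)Y(\overline XX)=\overline YY\oplus\overline YZY\oplus\overline YYZ\oplus\overline YZYZ.
\]
By freeness only the first summand contributes, so $XY\overline X$ is irreducible. The product of its left and right dimensions is at least $\lambda_1^2$. Hence it is not isomorphic to $L^2(N)$, which gives $N'\cap M=N'\cap P=\C$.

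Suppose that $L$ is an intermediate subfactor with $[L:N]=\lambda_1$. Every summand of $L^2(L)\ominus L^2(N)$ has both dimensions at most $\lambda_1-1$. So $L^2(L)$ is orthogonal to each $XY\overline X$. Thus $L\subseteq P$, and $L=P$ by comparing indices.

(2) Since ${}_NL^2(M)_M={}_NL^2(P)_P\,{}_PL^2(M)_M$, a string for $N\subseteq M$ is a pair of parallel strings of colours $1$ and $2$. Consider planar diagrams in which the two colours do not cross, and each box meets strings of one colour $i$ and is labelled by an element of $\cG_i$. We claim that these span the planar algebra of $N\subseteq M$.

By Frobenius reciprocity, it suffices to span the central vectors of a product $Y_1\cdots Y_k$, where each $Y_j$ is a summand of a tensor power of $\overline XX$ or of ${}_PL^2(M)_P$. Merge neighbours of the same colour. Then split each $Y_j$ into copies of $L^2(P)$ and irreducible summands of $\cH_1$ or $\cH_2$. The projections and isometries used in doing so are boxes of one colour. A term in which no $L^2(P)$ occurs has no central vectors, by freeness. In every other term a factor can be deleted. The claim follows by induction on $k$.

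A closed diagram is evaluated by repeatedly removing an innermost component, which has one colour $i$ and is a scalar determined by $\cG_i$. So the inner products of our spanning vectors, as well as the action of tangles on them, are determined by $\cG_1$ and $\cG_2$. This is the description of the free product.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$ and write $P_\omega=P'\cap P^\omega$. Given a composition, let $q_i$ act termwise on $P^\omega$ and define
\[
T_ix=E_{P_\omega}(q_ix)\qquad(x\in P_\omega,\ i=1,2).
\]
These are self-adjoint contractions of $L^2(P_\omega)$. We define $r(N\subseteq P\subseteq M)$ to be the spectral radius of $T_1T_2$ on the orthogonal complement of the common fixed vectors of $T_1$ and $T_2$.

\begin{lemma}\label{invariant}
The pair $(T_1,T_2)$ does not depend on the choice of $N_2$. Up to unitary equivalence, it is unchanged on reducing the composition by a non-zero projection of $N$. Consequently, for free compositions with a given $\lambda_1$, the number $r(N\subseteq P\subseteq M)$ depends only on the stable isomorphism class of $N\subseteq M$.
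\end{lemma}

\begin{proof}
For $x,y\in P_\omega$, the number $\ip{E_{N_2}x}{y}$ does not change when $N_2$ is conjugated by a unitary of $P$, since that unitary commutes with $x$ and $y$. This is the first assertion.

Given a projection $p\in N$, we may therefore assume that $p\in N_2$. Then $pN_2p$ is a valid choice for the reduced composition. The map $x\mapsto xp$ is a trace preserving isomorphism of $P_\omega$ onto $(pPp)_\omega$. The element $y^*E_{N_i}(x)$ commutes with the factor $N_i$, which contains $p$, so
\[
\tau(y^*E_{N_i}(x)p)=\tau(p)\,\tau(y^*E_{N_i}(x)).
\]
This is the second assertion. Finally, reduction is an equivalence of bimodule categories and so preserves freeness. By Lemma \ref{free}(1), an isomorphism between reductions of two such subfactors matches the middle factors.
\end{proof}

\section{Gluing two subfactors in general position}

The aim of this section is Proposition \ref{gluing}. It identifies two given hyperfinite factors with one infinite tensor product of matrix algebras, in such a way that each tensor factor is in general position for at least one of two given subfactors. The following lemma supplies the individual tensor factors.

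\begin{lemma}\label{general}
Let $R$ be a hyperfinite factor and $\cH$ an $R$-$R$ bimodule without non-zero central vectors. Let $F\subseteq\cH$ be finite, $A\subseteq R$ a matrix subalgebra, $k\geq2$ and $\epsilon>0$. Then there is a copy $K$ of $M_k(\C)$ in $A'\cap R$ such that
\[
|\ip{x\xi}{\eta y}|\leq\epsilon\|x\|_2\|y\|_2
\]
whenever $\xi,\eta\in F$, $x,y\in A\vee K$, and at least one of $x,y$ is orthogonal to $A$.
\end{lemma}

\begin{proof}
Put $R_0=A'\cap R$ and let $(e_{ij})$ be matrix units of $A$. If $\zeta$ is $R_0$-central, then each $\zeta_{jl}=\sum_ie_{ij}\zeta e_{li}$ is $R$-central and hence zero. So $e_{jj}\zeta e_{ll}=e_{j1}\zeta_{jl}e_{1l}=0$ for all $j,l$, and $\zeta=0$.

Choose matrix subalgebras $M_k(\C)\cong L_0\subseteq L_1\subseteq\cdots$ that generate $R_0$, with $L_n$ of size $d_n$. The projections $\pi_n$ onto the $L_n$-central vectors of $\cH$ decrease to $0$, by what we have just seen. Fix an orthonormal basis of $L_0$ that consists of unitaries and contains $1$. Take basis elements $a,b$, not both equal to $1$, and any $\xi,\eta\in\cH$. For a Haar distributed unitary $u\in L_n$, consider
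\[
f_n(u)=\ip{uau^*\xi}{\eta\,ubu^*}.
\]
We claim that $f_n\to0$ in probability.

As an $L_n$-$L_n$ bimodule, $\cH$ is $L^2(L_n)\otimes\mathcal M$ for some Hilbert space $\mathcal M$, and the range of $\pi_n$ is $\C1\otimes\mathcal M$. The mean of $f_n$ is $\ip{(S\otimes1)\xi}{\eta}$, where
\[
Sz=\int uau^*\,z\,ub^*u^*\,du\qquad(z\in L_n).
\]
The operator $S$ commutes with conjugation by unitaries of $L_n$. It is therefore scalar on $\C1$ and on the matrices of trace zero. The first scalar is $\tau(ab^*)$. The trace of the operator $S$ is $d_n^2\tau(a)\tau(b^*)=0$, so the second scalar is $-\tau(ab^*)/(d_n^2-1)$. The mean of $f_n$ is thus at most
\[
\|\pi_n\xi\|\|\pi_n\eta\|+\frac{\|\xi\|\|\eta\|}{d_n^2-1}
\]
in absolute value, and this tends to $0$.

Further, $|f_n(u)-f_n(v)|\leq4\|\xi\|\|\eta\|\|u-v\|$, and the operator norm is at most the unnormalised Hilbert-Schmidt norm. A real function on $U(d)$ that is $C$-Lipschitz for the latter norm differs from its mean by more than $\delta$ with probability at most $2\exp(-(d-2)\delta^2/24C^2)$ \cite[Theorem 5.17]{Mck}. This proves the claim.

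Now let $x_0,y_0$ run through an orthonormal basis of $A$, and apply the claim to the finitely many pairs of vectors $x_0\xi,\eta y_0$ with $\xi,\eta\in F$. For large $n$ there is a $u$ that makes all the numbers $\ip{x_0uau^*\xi}{\eta y_0ubu^*}$ as small as we please. With $K=uL_0u^*$, these are the matrix entries of the forms to be estimated, in orthonormal bases whose sizes do not depend on $n$.
\end{proof}

We say that an integer $n\geq1$ has \emph{type} $j\in\{0,1,2\}$ if $n\equiv j\pmod3$. For $i\in\{1,2\}$ we write $i'=3-i$. Given a decomposition $R=\overline\bigotimes_{n\geq1}K_n$ into matrix algebras, put $A_0=\C$ and $A_n=K_1\otimes\cdots\otimes K_n$. Define projections on $L^2(R)$ by
\[
v_j^m=\sum_{n>m,\ n\text{ of type }j}(E_{A_n}-E_{A_{n-1}}).
\]

\begin{proposition}\label{gluing}
For $i=1,2$, let $N_i\subseteq R_i$ be an irreducible hyperfinite subfactor of index $\lambda_i>1$, with Jones projection $e_i$. Let $\xi^i_1,\xi^i_2,\cdots$ be bounded vectors with dense span in $\cH(N_i\subseteq R_i)$, such that $\xi^i_1=e_i-\lambda_i^{-1}$. Then $R_1$ and $R_2$ can both be identified with a factor $R=\overline\bigotimes_{n\geq1}K_n$ in such a way that:
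\begin{enumerate}
\item each $K_n$ is a matrix algebra of size at least $2$, and of size exactly $2$ if $n$ has type $0$;
\item for $i=1,2$, $m\geq1$ and $\xi,\eta\in\{\xi^i_1,\cdots,\xi^i_m\}$,
\begin{equation}\label{key}
\|(1-v_{i'}^m)\,\Phi_{\xi,\eta}\,(v_0^m+v_i^m)\|\leq2^{1-m}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a $\|\cdot\|_2$-dense sequence in each $R_i$. We construct embeddings of $A_n$ in $R_1$ and in $R_2$ inductively. Suppose that $A_{n-1}$ has been embedded in both. We call a choice of $K_n$ in $A_{n-1}'\cap R_i$ \emph{general} if it satisfies the conclusion of Lemma \ref{general} for the bimodule $\cH(N_i\subseteq R_i)$, with $A=A_{n-1}$, $F=\{\xi^i_1,\cdots,\xi^i_n\}$ and $\epsilon=2^{-n}$.

If $n$ has type $0$, choose a general copy of $M_2(\C)$ in each of $R_1$ and $R_2$. Suppose that $n$ has type $i\in\{1,2\}$. First choose a non-trivial matrix algebra $K_n\subseteq A_{n-1}'\cap R_{i'}$ so that the first $n$ terms of the dense sequence of $R_{i'}$ are within $1/n$ of $A_n$. This is possible since $A_{n-1}'\cap R_{i'}$ is hyperfinite. Then choose a general copy of the same matrix algebra in $R_i$. The union of the $A_n$ is dense in both factors, and so identifies them.

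To prove \eqref{key}, take unit vectors $x$ in the range of $v_0^m+v_i^m$ and $y$ in the range of $1-v_{i'}^m$. Write $x_n=(E_{A_n}-E_{A_{n-1}})x$, and define $y_n$ likewise. Grouping terms by the larger of the two indices gives
\[
\ip{\Phi_{\xi,\eta}x}{y}=\sum_{n>m}\Big(\ip{\Phi_{\xi,\eta}x_n}{E_{A_n}y}+\ip{\Phi_{\xi,\eta}E_{A_{n-1}}x}{y_n}\Big).
\]
If $n>m$ has type $i'$, then $x_n=y_n=0$. Otherwise $K_n$ is general in $R_i$, and each of the two terms is at most $2^{-n}$ in absolute value.
\end{proof}

\section{The deformed compositions and their freeness}

We now fix $N_1,N_2\subseteq R=\overline\bigotimes_nK_n$ as in Proposition \ref{gluing}. From these we build a one-parameter family of compositions, and show that every member of the family is free.

For each $n$ of type $0$ let $\tilde K_n$ be a second copy of $K_n=M_2(\C)$. Put
\[
B=\overline{\bigotimes}_{n\text{ of type }0}\tilde K_n,\qquad P=R\,\overline\otimes\,B.
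\]
Let $\sigma_n\in K_n\otimes\tilde K_n$ be the flip, a self-adjoint unitary. For real $t$, define
\[
\rho_t=\bigotimes_{n\text{ of type }0}\mathrm{Ad}(\cos t+\sqrt{-1}\,\sigma_n\sin t),
\]
acting as the identity on the remaining $K_n$. This is an automorphism of $P$, and we also regard it as a unitary on $L^2(P)$. Put $N=N_1\overline\otimes B$, and let $M_t$ be the basic construction of $\rho_t(N_2\overline\otimes B)\subseteq P$. Our compositions are
\[
N\subseteq P\subseteq M_t.
\]
The inclusion $P\subseteq M_t$ is isomorphic to $R\overline\otimes B\subseteq\langle R,e_2\rangle\overline\otimes B$. So the standard invariants of the two halves are those of $N_1\subseteq R$ and $R\subseteq\langle R,e_2\rangle$, whatever the value of $t$.

Let $D\subseteq P$ be generated by $B$ and the $K_n$ of type $0$, and put $D_n=D\vee A_n$. For $j=1,2$ define projections on $L^2(P)$ by
\[
s=E_D,\qquad w_j^m=\sum_{n>m,\ n\text{ of type }j}(E_{D_n}-E_{D_{n-1}}),\qquad w_j=w_j^0.
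\]
Then $s+w_1+w_2=1$. All of these commute with $\rho_t$, since $\rho_t$ preserves every $D_n$.

It helps to picture these projections in a basis of elementary tensors, formed from orthonormal bases of the $K_n$ and $\tilde K_n$ that contain $1$. The projection $v_j^m\otimes1$ selects the tensors whose last entry different from $1$, among all the $K_n$, is at a place $n>m$ of type $j$. The projection $w_j^m$ does the same, but ignores the places of type $0$. Hence, for $j=1,2$,
\begin{equation}\label{order}
v_j^m\otimes1\leq w_j^m\leq(v_0^m+v_j^m)\otimes1,\qquad s-E_B\leq v_0^0\otimes1.
\end{equation}

\begin{proposition}\label{isfree}
The composition $N\subseteq P\subseteq M_t$ is free for every $t$.
\end{proposition}

\begin{proof}
The bimodules of this composition are $\cH_i=\cH(N_i\subseteq R)\otimes L^2(B)$, with both actions on $\cH_2$ composed with $\rho_t^{-1}$. The vectors $\xi^i_l\otimes b$, for $b\in B$, are bounded and have dense span in $\cH_i$. The operator $\Psi$ defined by two of these vectors has the form $\Phi_{\xi,\eta}\otimes a$ if $i=1$, and $\rho_t(\Phi_{\xi,\eta}\otimes a)\rho_t^{-1}$ if $i=2$. Here $\xi,\eta$ are among the $\xi^i_l$ and $a$ is a bounded operator on $L^2(B)$. In both cases \eqref{key} and \eqref{order} give
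\begin{equation}\label{pingpong}
\|(1-w_{i'}^m)\,\Psi\,w_i^m\|\longrightarrow0\qquad(m\to\infty).
\end{equation}

Consider an alternating product $\cH=\cH_{i_1}\cdots\cH_{i_k}$. Let $\zeta,\zeta'\in\cH$ be elementary tensors of vectors of the above kind. By \eqref{compose}, $\Phi_{\zeta,\zeta'}=\Psi_k\cdots\Psi_1$, where $\Psi_l$ satisfies \eqref{pingpong} with $i=i_l$.

For each $n$ of type $i_1$, choose a unitary $x_n\in K_n$ of trace zero. It lies in the range of $w_{i_1}^{n-1}$. Since $w_{i_1'}^{n-1}=w_{i_1'}^n$, the distance from $\Psi_1x_n$ to the range of $w_{i_1'}^n$ tends to $0$. We have $i_{l+1}=i_l'$, so we may apply \eqref{pingpong} repeatedly with $m=n$. We find that the distance from $\Psi_k\cdots\Psi_1x_n$ to the range of $w_{i_k'}^n$ tends to $0$. That range is orthogonal to $x_n\in D_n$. Therefore
\[
\ip{x_n\zeta x_n^*}{\zeta'}=\ip{\Phi_{\zeta,\zeta'}x_n}{x_n}\longrightarrow0.
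\]
By density, the unitaries $\zeta\mapsto x_n\zeta x_n^*$ of $\cH$ tend weakly to $0$. They fix every central vector, so $\cH$ has none except $0$.
\end{proof}

\section{The spectral radius and the main theorem}

The remaining task is to recover $t$ from the composition. We will see that $T_1T_2$ is the restriction of a triangular operator with three diagonal blocks. One block is explicit, and the other two have norm at most
\[
\gamma=\big((\lambda_1-1)(\lambda_2-1)\big)^{-1/2}.
\]
Since $\lambda_1,\lambda_2\geq2$, we have $\gamma<1$ unless $\lambda_1=\lambda_2=2$.

\begin{proposition}\label{radius}
Suppose that $\gamma\leq\cos^4t<1$. Then $M_t'\cap N^\omega=\C$ and $r(N\subseteq P\subseteq M_t)=\cos^4t$.
\end{proposition}

\begin{proof}
Let $q_1,q_2$ be the operators on $L^2(P)$ attached to our composition, and put
\[
s_1=E_B,\qquad s_2=\rho_tE_B\rho_t^{-1},\qquad u_i=s-s_i+w_i.
\]
Thus $s_i\leq s$ and $1=s_i+u_i+w_{i'}$. Since $B\subseteq N$ and $\rho_t(B)\subseteq\rho_t(N_2\overline\otimes B)$, we also have $q_is_i=s_i$.

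\emph{Step 1: the angle between $s_1$ and $s_2$.} Let $b\in\tilde K_n$ have trace zero. Then
\[
\rho_t(1\otimes b)=\cos^2t\,(1\otimes b)+\sin^2t\,(b\otimes1)+\sqrt{-1}\cos t\sin t\,[\sigma_n,1\otimes b].
\]
The expectation of $\sigma_n$ onto $\tilde K_n$ is a scalar, so $E_B\rho_{\pm t}(b)=(\cos^2t)b$. It follows that $s_1s_2s_1$ multiplies an elementary tensor of $B$ with $l$ entries of trace zero, the others being $1$, by $\cos^{4l}t$. Hence $s_1s_2$ has spectral radius $\cos^4t$ on $L^2(P)\ominus\C$.

\emph{Step 2: passing to central sequences.} Let $F_m$ be the matrix algebra generated by the $K_n$ and $\tilde K_n$ with $n\leq m$. Let $c_m$ be the projection onto $L^2(F_m'\cap P)\ominus\C$. It commutes with $\rho_t$, $s$, $s_i$ and $w_i$. By \eqref{order}, and since $c_m$ selects non-scalar tensors whose entries at places $n\leq m$ are $1$,
\[
c_m(s-E_B+w_i)\leq(v_0^m+v_i^m)\otimes1.
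\]
We combine this with the first formula of \eqref{q} and with \eqref{key} for $\xi=\eta=\xi^i_1$, conjugating by $\rho_t$ when $i=2$. The result is
\begin{equation}\label{almost}
\|(1-w_{i'})\,q_i\,c_mu_i\|\longrightarrow0\qquad(m\to\infty).
\end{equation}

Let all these operators act termwise on the Hilbert space ultrapower $L^2(P)^\omega$, which contains $L^2(P^\omega)$. There the $c_m$ decrease to a projection $c$, with range $\mathcal K$ say. It commutes with $s$, $s_i$ and $w_i$. The algebras $F_m'\cap P^\omega$ decrease to $P_\omega$, so $cx=E_{P_\omega}(x)-\tau(x)$ for $x\in P^\omega$. Put $\tilde T_i=cq_i|_{\mathcal K}$. Then $L^2(P_\omega)\ominus\C$ is a subspace of $\mathcal K$ invariant under $\tilde T_i$, and $\tilde T_i$ restricts on it to $T_i$.

Let $\zeta\in u_i\mathcal K$. Since $\zeta=c_mu_i\zeta$ for every $m$, \eqref{almost} shows that $q_i\zeta$ lies in the range of $w_{i'}$. In particular $\ip{q_i\zeta}{\zeta}=0$, and the second formula of \eqref{q} gives $\|q_i\zeta\|^2=\|\zeta\|^2/(\lambda_i-1)$. We have shown that
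\begin{equation}\label{rules}
\tilde T_i=1\text{ on }s_i\mathcal K,\qquad
\tilde T_i(u_i\mathcal K)\subseteq w_{i'}\mathcal K,\qquad
\|\tilde T_i|_{u_i\mathcal K}\|\leq(\lambda_i-1)^{-1/2}.
\end{equation}

\emph{Step 3: the triangular form.} Put $Z=\tilde T_1\tilde T_2$ and recall that $w_i\leq u_i$. By \eqref{rules}, $Z$ maps $w_2\mathcal K$ into itself with norm at most $\gamma$. Likewise $Z^*=\tilde T_2\tilde T_1$ maps $w_1\mathcal K$ into itself with norm at most $\gamma$. For $\zeta\in s\mathcal K$ we have $\tilde T_2\zeta\in s_2\zeta+w_1\mathcal K$, and so
\begin{equation}\label{middle}
Z\zeta\in s_1s_2\zeta+w_2\mathcal K.
\end{equation}
Thus $Z$ is upper triangular for the decomposition $\mathcal K=w_2\mathcal K\oplus s\mathcal K\oplus w_1\mathcal K$. The middle diagonal block is $s_1s_2$, and the other two have norm at most $\gamma$. By Step 1, the spectral radius of $Z$ is at most $\cos^4t$. By the spectral radius formula, the same holds for its restriction $T_1T_2$ to $L^2(P_\omega)\ominus\C$.

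For the reverse inequality, choose unitaries $b_n\in\tilde K_{3n}$ of trace zero. They define a unitary $b\in P_\omega$ of trace zero, with $s_1b=b$ and $s_1s_2b=(\cos^4t)b$. By \eqref{middle} and the invariance of $w_2\mathcal K$,
\[
\ip{(T_1T_2)^kb}{b}=\cos^{4k}t\qquad(k\geq1).
\]
So the spectral radius of $T_1T_2$ on $L^2(P_\omega)\ominus\C$ is exactly $\cos^4t$.

Since this number is less than $1$, the only common fixed vectors of $T_1$ and $T_2$ are the scalars. This gives the stated value of $r$. Finally, an element $x\in M_t'\cap N^\omega$ lies in $P_\omega$ and is fixed by $q_1$. It commutes with the Jones projection of $\rho_t(N_2\overline\otimes B)\subseteq P$, so it is fixed by $q_2$ as well. Hence $x$ is a scalar.
\end{proof}

The main theorem now follows by collecting these results.

\begin{theorem}\label{main}
Let $\cG_1$ and $\cG_2$ be the standard invariants of irreducible hyperfinite subfactors of finite indices $\lambda_1,\lambda_2>1$, not both equal to $2$. Then there is a family of irreducible hyperfinite subfactors $N\subseteq M$, indexed by the interval
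\[
\Big[\big((\lambda_1-1)(\lambda_2-1)\big)^{-1/2},\,1\Big),
\]
no two of which are stably isomorphic. Each has standard invariant $\cG_1*\cG_2$ and satisfies $M'\cap N^\omega=\C$.
\end{theorem}

\begin{proof}
Let $N_1\subseteq R_1$ realise $\cG_1$. Realise $\cG_2$ by a hyperfinite subfactor, and write it as the basic construction $R_2\subseteq\langle R_2,e_2\rangle$ of some $N_2\subseteq R_2$. Apply Proposition \ref{gluing} and form the compositions $N\subseteq P\subseteq M_t$, for those $t\in(0,\pi/2)$ with $\cos^4t\geq\gamma$. The factor $M_t$ is an amplification of the hyperfinite factor $N_2\overline\otimes B$, so all three factors are hyperfinite.

By Proposition \ref{isfree} and Lemma \ref{free}, $N\subseteq M_t$ is irreducible with standard invariant $\cG_1*\cG_2$. By Proposition \ref{radius} and Lemma \ref{invariant}, we have $M_t'\cap N^\omega=\C$, and the stable isomorphism class of $N\subseteq M_t$ determines $\cos^4t$. This number runs through $[\gamma,1)$.
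\end{proof}

In particular these free products are non-amenable, by the classification theorem of \cite{Ppa}. So among the free products of standard invariants of proper irreducible hyperfinite subfactors, those with a unique hyperfinite realisation are exactly the amenable ones.

\section{Comparison with the Bisch-Nicoara subfactors}

The subfactors of \cite{BscNcr} remain distinct after tensoring with a factor. In this last section we check that ours do too, and then specialise to the Fuss-Catalan case treated there.

\begin{proposition}
For any factor $Q$, the subfactors $N\overline\otimes Q\subseteq M_t\overline\otimes Q$ obtained from those of Theorem \ref{main} are pairwise stably non-isomorphic.
\end{proposition}

\begin{proof}
Tensoring with $Q$ preserves freeness. By Lemma \ref{invariant}, it is enough to see that $r$ is still $\cos^4t$. In the proof of Proposition \ref{radius}, tensor every operator with the identity of $L^2(Q)$. The norm estimates, and hence the bound on the spectral radius of $Z$, are unaffected.

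The expectation onto $Q^\omega$ maps $(P\overline\otimes Q)_\omega$ onto $Q_\omega$. Hence $L^2((P\overline\otimes Q)_\omega)$ is the orthogonal sum of $L^2(Q_\omega)$, which is fixed by $T_1$ and $T_2$, and a subspace of $\mathcal K$. Let $x$ be a central sequence in the latter subspace. Both $q_i$ and $c$ are $Q$-bimodular, so $cq_ix$ commutes with $Q$ as well as with $P$. Thus $cq_ix=T_ix$.

As before, $T_1T_2$ has spectral radius at most $\cos^4t$ on this subspace, and the sequence $b$ gives equality. Since $\cos^4t<1$, this subspace is the orthogonal complement of the common fixed vectors.
\end{proof}

Taking $Q$ hyperfinite gives a second continuum of realisations of $\cG_1*\cG_2$. It is disjoint from the first, since $T_1$ and $T_2$ now have non-scalar common fixed vectors.

The Fuss-Catalan standard invariant with successive indices $\lambda_1,\cdots,\lambda_k$ is the free product of the Temperley-Lieb-Jones invariants of these indices \cite{BscJns}. By \cite{Jns} and \cite[Theorems 1.1 and 9.1]{BscNcr}, the Temperley-Lieb-Jones invariant is realised by a hyperfinite subfactor at every index in
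\[
J=\{4\cos^2(\pi/n):n\geq4\}\cup\{4,5,\cdots,19\}\cup[20,\infty).
\]

\begin{corollary}
Let $k\geq2$ and $\lambda_1,\cdots,\lambda_k\in J$, with $\lambda_1\cdots\lambda_k>4$. Then the Fuss-Catalan standard invariant with these successive indices is realised by a continuum of pairwise stably non-isomorphic hyperfinite subfactors.
\end{corollary}

\begin{proof}
Propositions \ref{gluing} and \ref{isfree} place no restriction on the indices. Used repeatedly with Lemma \ref{free}, they realise the free product of the first $k-1$ invariants by an irreducible hyperfinite subfactor. Now apply Theorem \ref{main} to this subfactor and one of index $\lambda_k$.
\end{proof}

For integers $\lambda_1,\cdots,\lambda_k\geq5$, such a continuum was obtained in \cite[Theorem 1.4]{BscNcr}. On the other hand, our method needs an intermediate subfactor along which to re-glue. It says nothing about the Temperley-Lieb-Jones invariants themselves, or about other invariants that are not free products, and we have not treated reducible subfactors. Popa's conjecture remains open in that generality.

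\end{document}
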